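\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pedge}{\mathbf{P_{edge}}}
\newcommand{\Pn}{\mathbf{P}_{n}}
\newcommand{\seg}{\operatorname{seg}}
\newcommand{\dg}{^{\circ}}

\begin{document}

\title[Polyhedra of least total edge length]{On convex polyhedra of least total edge length: a proof of Melzak's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem $\Pedge$ of minimizing the total edge length $L$ of a convex polyhedron in $\R^3$ of given volume $V$, where the number of faces is free. In 1965 Melzak conjectured that the right triangular prism with equal edges is optimal. We prove this conjecture: $L^3\ge 972\sqrt3\,V$, with equality only for that prism. We first bound $V$ from above and $L$ from below in terms of the face areas. These bounds show that a polyhedron which is at least as good as the prism has five large faces, arranged as in a prism, and that all its other faces are very small. We then solve the problem for polyhedra of prism type, and show that a nearly optimal one has no vertex whose truncation shortens the edges. Finally, a first order optimality condition rules out the small faces.
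\end{abstract}

\maketitle

\section{Introduction}

For a convex polyhedron $K\subset\R^3$ with nonempty interior, let $V(K)$ be its volume and let
\[
L(K)=\sum_{e\text{ edge of }K}|e|
\]
be its total edge length. We study the problem $\Pedge$ of minimizing the scale invariant quotient $L/V^{1/3}$. The quotient equals $12.238\ldots$ for the regular tetrahedron and $12$ for the cube. For the \emph{regular prism}, that is, the right triangular prism with nine equal edges, it equals
\[
L_0:=(972\sqrt3)^{1/3}=2^{2/3}\,3^{11/6}=11.896\ldots
\]

Melzak \cite{Melzak} conjectured that $L_0$ is the minimum; see also \cite[Chapter B]{CFG}. Related problems were solved early. Besicovitch and Eggleston \cite{BE} showed that the cube has the least edge length among convex polyhedra containing a given ball. Aberth \cite{Aberth} and K\"omhoff \cite{Komhoff} compared $L$ with the surface area. Together with the isoperimetric inequality, Aberth's estimate gives $L>9.54\,V^{1/3}$. Problem $\Pedge$ itself was studied in the theses of Rentzmann \cite{Rentzmann} and Berger \cite{Berger}, and a higher dimensional version by Scott \cite{Scott}. Valfells \cite{Valfells} derived local conditions for minimizers with a bounded number of faces. Kadlicsk\'o, L\'angi and Lyu \cite{KLL} confirmed the conjecture for parallelohedra. To our knowledge, even the existence of a minimizer of $\Pedge$ has remained open.

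\subsection{Statement of the problems $\Pedge$ and $\Pn$}
Problem $\Pedge$ has no obvious compactness, because cutting off a sufficiently sharp vertex decreases $L/V^{1/3}$. As in \cite{Valfells}, we therefore also use the problem $\Pn$ of minimizing $L/V^{1/3}$ among convex polyhedra with at most $n$ faces. It has a solution for every $n\ge4$, see Appendix~\ref{app:B}. Our main result is the following.

\begin{theorem}\label{th:main}
Every convex polyhedron in $\R^3$ satisfies $L^3\ge 972\sqrt3\,V$. Equality holds only for regular prisms.
\end{theorem}

\begin{definition}
A convex polyhedron is \emph{competitive} if $L\le L_0V^{1/3}$. Two faces are \emph{adjacent} if they share an edge. A polyhedron is of \emph{prism type} if it is combinatorially equivalent to a triangular prism.
\end{definition}

\subsection{Structure and Results of the Article}
In Section~\ref{sec:tools} we bound the volume in terms of the face areas (Lemma~\ref{lem:vol}), and we divide the length of each edge, not necessarily equally, between its two faces. The result is one inequality, Corollary~\ref{cor:master}, in which every face contributes a function of one variable.

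In Section~\ref{sec:five} we combine it with Euler's formula. Theorem~\ref{th:five} shows that the five largest faces of a competitive polyhedron are arranged as in a prism. In Section~\ref{sec:rest}, Theorem~\ref{th:rest} bounds the total area and perimeter of all other faces.

In Section~\ref{sec:prism} we treat polyhedra of prism type. We prove the sharp inequality for them in Theorem~\ref{th:prism}, and we show in Theorem~\ref{th:sharp} that nearly optimal ones have no sharp vertex. In Section~\ref{sec:proof} we apply this to a solution of $\Pn$ and obtain Theorem~\ref{th:main}.

The ingredients are classical: Minkowski's first inequality for mixed volumes \cite[Theorem 7.2.1]{Schneider}, the weighted (Wulff) form of Lhuilier's inequality for polygons, averaging over faces by Euler's formula in the manner of Fejes T\'oth \cite{FT}, and finite Fourier series of polygons \cite{Schoenberg}. All decimal numbers below are values of explicit elementary expressions, rounded in the safe direction, and can be checked with a calculator.

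\section{Face Areas, Volume and Edge Length}\label{sec:tools}

\subsection{An Upper Bound for the Volume}
Let $K$ have faces of areas $A_1\ge A_2\ge\dots$. Put $s_i=\min\{1,\sqrt{A_i}\}$ and $q_i=\sqrt{1-s_i^2}$. We call $s_i$ the \emph{size} of the $i$-th face, and set $s_i=0$ if there is no such face. In Sections \ref{sec:tools}--\ref{sec:rest} we scale $K$ so that
\begin{equation}\label{eq:norm}
\sum_i(1-q_i)=2 .
\end{equation}
This is possible since the sum grows continuously from $0$ to the number of faces. Define
\[
Y=\sum_i q_is_i^2>0,\qquad \mu(s)=1-(1-s^2)^{3/2}.
\]
Then $\mu(s_i)=q_is_i^2+1-q_i$, so $\sum_i\mu(s_i)=Y+2$.

\begin{lemma}\label{lem:vol}
We have $V(K)\le Y/(3\sqrt\pi)$.
\end{lemma}

\begin{proof}
Let $\nu_i$ be the outer unit normals of the faces, let $\rho=1/\sqrt\pi$, and let
\[
Q=\{x:\ |x|\le\rho,\ x\cdot\nu_i\le\rho q_i\text{ for all }i\}.
\]
The body $Q$ is a ball with caps of heights $\rho h_i$ removed, where $h_i=1-q_i$. By \eqref{eq:norm},
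\[
V(Q)\ge\frac{\pi\rho^3}{3}\Big(4-\sum_i h_i^2(3-h_i)\Big)=\frac\rho3\sum_i h_i(1-h_i)(2-h_i)=\frac{\rho Y}{3}.
\]
The mixed volume satisfies $V(K,K,Q)\le\frac13\sum_iA_i\rho q_i=\rho Y/3$. Minkowski's inequality $V(K,K,Q)^3\ge V(K)^2V(Q)$ now gives $V(K)\le\rho Y/3$.
\end{proof}

\subsection{Weighted Perimeters}
For $0\le w\le r$ let $\seg(w,r)=r^2\arccos(w/r)-w\sqrt{r^2-w^2}$. This is the area cut off from a disc of radius $r$ by a line at distance $w$ from the centre. Put
\[
c(w_1,\dots,w_k;r)=\Big(\pi r^2-\sum_{j=1}^k\seg(w_j,r)\Big)^{1/2}.
\]

\begin{lemma}\label{lem:wulff}
Let the sides of a convex polygon of area $A$ carry nonnegative weights. Suppose that all weights are at least $r$, except for at most $k$ of them, which are at least $w_1,\dots,w_k$ respectively. Then half the weighted perimeter is at least $c(w_1,\dots,w_k;r)\sqrt A$.
\end{lemma}

\begin{proof}
Intersect the disc $|x|\le r$ with the half planes $x\cdot\nu_j\le w_j$, where the $\nu_j$ are the outer normals of the exceptional sides. The resulting set has area at least $c^2$. Its mixed area with the polygon is at most half the weighted perimeter. Apply Minkowski's inequality in the plane.
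\end{proof}

For $k\ge3$ equal weights we have $c(w,\dots,w;w\sec\frac\pi k)=w\sqrt{k\tan\frac\pi k}$.

A \emph{weighting} of $K$ assigns to each edge two nonnegative weights with sum $2$, one in each of its faces. Let $x_f$ be half the weighted perimeter of the face $f$, so that $L=\sum_fx_f$. We say that $f$ has \emph{coefficient} $c$ if Lemma~\ref{lem:wulff} gives $x_f\ge c\,s_f$. For a parameter $\alpha>0$, the \emph{contribution} of $f$ is $x_f-\alpha\mu(s_f)$.

\begin{corollary}\label{cor:master}
If $K$ is competitive, then for every weighting and every $\alpha>0$ the sum of all contributions is at most
\[
\tau(\alpha):=\frac{6.8488}{\sqrt\alpha}-2\alpha .
\]
\end{corollary}

\begin{proof}
The sum equals $L-\alpha(Y+2)$. By Lemma~\ref{lem:vol},
\begin{equation}\label{eq:LY}
L\le CY^{1/3},\qquad C^3=\frac{324\sqrt3}{\sqrt\pi}<316.62 .
\end{equation}
Finally, $\max_{Y>0}(CY^{1/3}-\alpha Y)=2(C/3)^{3/2}\alpha^{-1/2}$, and $2(C/3)^{3/2}<6.8488$.
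\end{proof}

A face with coefficient $c$ and size in an interval $I$ contributes at least
\[
\Phi(c,\alpha;I):=\min_{s\in I}\big(cs-\alpha\mu(s)\big).
\]

\begin{remark}\label{rem:phi}
All values of $\Phi$ below are obtained as follows. The function $cs-\alpha\mu(s)$ is concave on $[0,1/\sqrt2]$ and convex on $[1/\sqrt2,1]$. So for $I\subset[0,1/\sqrt2]$ the minimum is at an endpoint. Now let $I=[t,1]$ with $t\le 1/\sqrt2$, and put $v=2c/(3\alpha)$. If $v\ge1$, the function is increasing. If $v<1$, the minimum is the smaller of the value at $t$ and the local minimum
\[
\alpha\Big(\tfrac12(1+v)^{3/2}-\tfrac12(1-v)^{3/2}-1\Big).
\]
\end{remark}

\subsection{The Standard Weighting}
We specify a weighting by choosing some \emph{distinguished} faces and a \emph{radius} $r_f\in[1,2]$ for each of them. An edge between a distinguished face $f$ and an undistinguished face $g$ has weight $r_f$ in $f$ and weight $2-r_f$ in $g$. Unless stated otherwise, all other weights are $1$.

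In the \emph{standard weighting} all radii are $1.6$. A distinguished face with $k$ distinguished neighbours then has coefficient $c_k$, where $c_k=c(1,\dots,1;1.6)$ with $k$ ones for $k\le3$, and $c_k=\sqrt{k\tan(\pi/k)}>\sqrt\pi$ for $k\ge4$. Numerically,
\[
\begin{array}{c|cccccccc}
k&0&1&2&3&4&5&6&7\\\hline
c_k&2.8359&2.6454&2.4402&2.2160&2&1.9059&1.8612&1.8360
\end{array}
\]
An undistinguished face with at most $j$ distinguished neighbours has coefficient $d_j$, where $d_2=c(0.4,0.4;1)$ and $d_j=0.4\sqrt{j\tan(\pi/j)}$ for $j\ge3$. Thus
\[
d_2\ge1.2474,\qquad d_3\ge0.9118,\qquad d_4=0.8,\qquad d_5\ge0.7623,\qquad d_j\ge0.7089\text{ for all }j.
\]
Since $\mu(0.28)=0.115264$, we have for every weighting:
\begin{equation}\label{eq:small}
\text{a face of size at most $0.28$ with coefficient at least $0.4117\,\alpha$ contributes at least $0$.}
\end{equation}
In the standard weighting this covers all undistinguished faces of size at most $0.28$, provided $\alpha\le1.72$.

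\section{The Five Largest Faces}\label{sec:five}

Let $\Gamma_k$ be the adjacency graph of the $k$ largest faces, with ties broken arbitrarily. It is a simple planar graph, so it has at most $3k-6$ edges when $k\ge3$.

\begin{theorem}\label{th:five}
Let $K$ be competitive. Then
\[
s_4\ge0.4,\qquad s_5\ge0.22,\qquad s_6<0.365,\qquad s_7<0.28,
\]
and $\Gamma_5$ is the complete graph on five vertices minus one edge. If $s_5<0.42$, then the fifth face has degree $3$ in $\Gamma_5$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{cc|cccccc|c}
$\alpha$&$t$&$k=0$&$1$&$2$&$3$&$4$&$5$&$\tau(\alpha)\le$\\\hline
1.50&0.28&0.621&0.567&0.510&0.447&0.387&0.337&2.5921\\
1.42&0.435&0.850&0.767&0.678&0.580&0.486&0.407&2.9074\\
1.85&0.4&&&0.494&&&&1.3354\\
1.58&0.42&&&0.6258&0.5316&0.3492&&2.2887\\
1.72&0.4&&&0.580&0.414&&&1.7822\\
1.47&0.365&0.751&0.681&0.606&0.525&0.4447&0.3643&2.7089\\
1.70&0.4&&&&0.4316&&&1.8529
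\end{tabular}
\medskip
\caption{Lower bounds for $\Phi(c_k,\alpha;[t,1])$.}\label{tab:1}
\end{table}

\begin{proof}
In each step we suppose that the claim fails, and we find contributions whose sum exceeds $\tau(\alpha)$. This contradicts Corollary~\ref{cor:master}. We use Table~\ref{tab:1} and, unless stated otherwise, the standard weighting. Faces that are not mentioned contribute at least $0$ by \eqref{eq:small}. The letter $k$ denotes the number of distinguished neighbours of a distinguished face.

\smallskip\emph{Step 1: $s_7<0.28$.} Distinguish all $N\ge7$ faces of size at least $0.28$, and take $\alpha=1.5$. The first row of the table continues with $0.298$ for $k=6$, $0.276$ for $k=7$, and $0.219$ for $k\ge8$. So each distinguished face contributes at least $0.287+0.05(6-k)$. By Euler's formula $\sum(6-k)\ge12$. The sum is therefore at least $0.287N+0.6\ge2.609$.

\smallskip\emph{Step 2: $s_6<0.435$.} Distinguish the six largest faces, and take $\alpha=1.42$. Each contributes at least $0.486+0.079(4-k)$, and $\sum(4-k)\ge0$. The sum is at least $2.916$.

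\smallskip\emph{Step 3: $s_4\ge0.4$.} First suppose $s_3<0.4$. Distinguish the two largest faces, with radius $1.3$, and take $\alpha=2.5$. They have coefficient $c(1;1.3)\ge2.229$, and each contributes at least $-0.307$. All other faces have coefficient $c(0.7,0.7;1)\ge1.597$ and contribute at least $0$. But $-0.614>\tau(2.5)=-0.668\ldots$

Now suppose $s_3\ge0.4>s_4$. Distinguish the three largest faces, and take $\alpha=1.85$. By planarity, at most two other faces are adjacent to all three. Each of these contributes at least $\Phi(d_3,\alpha;[0,0.4])\ge-0.062$. The others contribute at least $\Phi(d_2,\alpha;[0,0.4])=0$. The sum is at least $3\cdot0.494-0.124=1.358$.

\smallskip\emph{Step 4: if $s_5\ge0.42$, then $\Gamma_5$ has nine edges; if $s_5<0.42$, then $\Gamma_4$ is complete.} In the first case distinguish five faces, and take $\alpha=1.58$. Suppose two edges of the complete graph are missing. Then either four degrees are at most $3$, or one is at most $2$ and two more are at most $3$. The five faces thus contribute at least $2\cdot0.3492+2\cdot0.5316+0.6258=2.3874$. The sixth contributes at least $\Phi(d_5,\alpha;[0,0.435])\ge-0.095$. The sum is at least $2.2924$.

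In the second case distinguish four faces, and take $\alpha=1.72$. If an edge is missing, they contribute at least $2\cdot0.580+2\cdot0.414$. The fifth and sixth faces each contribute at least $\Phi(d_4,\alpha;[0,0.42])\ge-0.099$. The sum is at least $1.790$.

\smallskip\emph{Step 5: $s_6<0.365$.} Distinguish six faces, and take $\alpha=1.47$. Each contributes at least $0.439+0.075(4-k)$. If $\Gamma_6$ has at most $11$ edges, the sum is at least $2.784$.

So $\Gamma_6$ is a triangulation. By Step 4 it contains a complete graph on four vertices, so it is not the octahedral graph. Hence its degrees are $3,3,4,4,5,5$, and the two faces of degree $3$ are not adjacent. Give these two the radius $2$, and the other four the radius $\sqrt2$. The coefficients $c_4,c_5$ remain valid. The two faces of degree $3$ now have coefficient $\sqrt{3\sqrt3}\ge2.2795$, and each contributes at least $0.5482$. An undistinguished face is adjacent to at most one of them. So it has coefficient $c(0;0.585)\ge0.733$, and \eqref{eq:small} applies. The sum is at least $2(0.5482+0.4447+0.3643)=2.7144$.

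\smallskip\emph{Step 6: if $s_5<0.42$, then $s_5\ge0.22$ and the fifth face is adjacent to three of the first four.} Distinguish four faces, and take $\alpha=1.7$. As $\Gamma_4$ is complete, no other face is adjacent to all four.

Suppose $s_5<0.22$, and use the radius $1.75$. The four faces have coefficient $c(1,1,1;1.75)\ge2.2552$, and each contributes at least $0.465$. The others have coefficient $0.25\cdot2.2795$ and contribute at least $0$. The sum is at least $1.86$.

Now suppose that $s_5\ge0.22$ and that the fifth face has at most two distinguished neighbours. Modify the standard weighting: an edge between the fifth face and an undistinguished face $g$ gets weight $1.2$ in the fifth face and $0.8$ in $g$. The fifth face has coefficient $c(0.4,0.4;1.2)\ge1.3725$ and contributes at least $0.147$. The later faces still have coefficient $d_3=c(0.4,0.4,0.4;0.8)$, and $\Phi(d_3,\alpha;[0,0.365])=0$. The sum is at least $4\cdot0.4316+0.147=1.8734$.
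\end{proof}

\section{The Remaining Faces}\label{sec:rest}

Let $K$ be competitive. We call its five largest faces \emph{principal}, and all others \emph{minor}. The three principal faces of degree $4$ in $\Gamma_5$ are \emph{lateral}, and the two of degree $3$ are the \emph{ends}.

The graph $\Gamma_5$ triangulates the sphere. Each of its six triangles consists of two lateral faces and one end. In the planar adjacency graph of $K$, every minor face lies in one of these triangles. The minor faces in one triangle form a \emph{cap}, which may be empty. A face of a cap is adjacent only to faces of the same cap and to the three principal faces \emph{bordering} that cap.

\begin{theorem}\label{th:rest}
The minor faces of a competitive polyhedron have total perimeter at most $0.092\,L$ and total area at most $0.000311\,L^2$.
\end{theorem}

\begin{proof}
Let $F$ be the smaller end, of size $\sigma\ge0.22$, and let $F'$ be the other end. By Theorem~\ref{th:five}, the lateral faces and $F'$ have size at least $0.4$, and $s_6\le\min\{\sigma,0.365\}$. Choose the row of Table~\ref{tab:2} that contains $\sigma$.

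\begin{table}[ht]
\centering
\begin{tabular}{c|ccccc|ccc}
&$\sigma$&$\alpha$&$u$&$r$&$r'$&$c_{\rm lat}$&$c'_{\rm lat}$&$c_{\rm min}$\\\hline
I&$[0.22,0.3]$&1.61&0.6&1.48&1.58&2.1577&2.1686&1.0472\\
II&$[0.3,0.365]$&1.61&0.7&1.43&1.53&2.1215&2.1325&1.1244\\
III&$[0.365,0.48]$&1.61&0.8&1.40&1.49&2.0841&2.0923&1.1668\\
IV&$[0.48,1]$&1.57&1&1.35&$\sqrt2$&1.9957&2&1.1519
\end{tabular}

\medskip
\begin{tabular}{c|cccc|cc|cc}
&$\Phi_{\rm lat}$&$\Phi'_{\rm lat}$&$\Phi_F$&$\Phi_{F'}$&$b$&$b'$&$t$&$\Phi_6$\\\hline
I&0.4593&0.4686&0.1854&0.5212&0.0932&0.0839&0.11&0.0860\\
II&0.4284&0.4378&0.2662&0.5212&0.1051&0.0957&0.12&0.0996\\
III&0.3961&0.4032&0.3523&0.5212&0.1159&0.1088&0.127&0.1093\\
IV&0.3543&0.3581&0.5724&0.5724&0.1183&0.1028&0.12&0.1044
\end{tabular}
\medskip
\caption{Parameters and bounds. Here $\tau(1.61)\le2.1777$ and $\tau(1.57)\le2.3260$.}\label{tab:2}
\end{table}

\emph{The first weighting.} Distinguish the principal faces. An edge between $F$ and a lateral face gets weight $u$ in $F$ and $2-u$ in the lateral face. The lateral faces have radius $r$, hence coefficient $c_{\rm lat}=c(1,1,1,2-u;r)$.
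\begin{itemize}
\item In rows I--III, the end $F$ has radius $2u$ and coefficient $2.2795\,u$. The end $F'$ has radius $1.65$ and coefficient $c(1,1,1;1.65)\ge2.2312$. The minor faces have coefficient $c_{\rm min}=c(2-r,2-r,0.35;1)$.
\item In row IV, both ends have radius $1.75$ and coefficient $2.2552$. The minor faces have coefficient $c_{\rm min}=c(0.65,0.65,0.25;1)$.
\end{itemize}
The numbers $\Phi_{\rm lat},\Phi_F,\Phi_{F'}$ are the resulting lower bounds for the contributions. (In row IV both ends have size at least $0.48$.) The principal faces together contribute at least $\tau(\alpha)-b$.

\smallskip\emph{The second weighting.} Suppose there is a sixth face. Change the radius of the lateral face that does not border its cap to $r'$. This face now has coefficient $c'_{\rm lat}=c(1,1,1,2-u;r')$ and contributes at least $\Phi'_{\rm lat}$. In row IV, also change the radius of the end that does not border this cap to $2$. That end then has coefficient $2.2795$ and contributes at least $0.5841$. The principal faces now contribute at least $\tau(\alpha)-b'$.

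The sixth face keeps the coefficient $c_{\rm min}$. The later faces have coefficient at least $c(0.35,0.35,0.35;0.7)\ge0.79$ in rows I--III, and at least $c(0;0.585)\ge0.733$ in row IV. By \eqref{eq:small} they contribute at least $0$. So the sixth face contributes at most $b'$.

The last column gives $\Phi_6=\Phi(c_{\rm min},\alpha;[t,t^*])$, where $t^*=0.3$ in row I and $t^*=0.365$ otherwise. In every row $\Phi_6>b'$. Therefore $s_6<t\le0.109\,c_{\rm min}$.

\smallskip\emph{Summation.} We return to the first weighting. A minor face has $x_f\ge c_{\rm min}s_f$, so
\begin{equation}\label{eq:sx}
s_f^2\le0.109\,x_f .
\end{equation}
Since $\mu(s)\le\frac32s^2$, its contribution is at least $0.7367\,x_f$. Let $X\ge0$ be the total contribution of the minor faces. Then
\begin{equation}\label{eq:X}
X\le L-\alpha Y-\frac{6.8488}{\sqrt\alpha}+0.1183 .
\end{equation}

We draw two conclusions from \eqref{eq:X}. First, by \eqref{eq:LY} we have $L-\alpha Y\le L-\alpha L^3/316.62$. This function increases on $[0,7]$, and for $L\le7$ it makes the right hand side of \eqref{eq:X} negative. Hence $L>7$. Second, as in Corollary~\ref{cor:master},
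\[
0.9853\,L-\alpha Y\le0.9853^{3/2}\,\frac{6.8488}{\sqrt\alpha}\le\frac{6.8488}{\sqrt\alpha}-0.1185 .
\]
Hence $X\le0.0147\,L$, and the $x_f$ of the minor faces sum to at most $0.01996\,L$. By \eqref{eq:sx} and $L>7$, their total area is at most $0.109\cdot0.01996\,L^2/7\le0.000311\,L^2$.

Finally, a minor face has at most one edge on an end, and this edge makes up at most half of its perimeter $P_f$. Its weight is at least $0.35$ in rows I--III and $0.25$ in row IV. All other weights are at least $2-r$. In every row this gives $x_f\ge0.2175\,P_f$, and the bound on the perimeters follows.
\end{proof}

\section{Polyhedra of Prism Type}\label{sec:prism}

We now drop the normalization \eqref{eq:norm}. Let $K$ be of prism type. Denote its two triangles by $p_0p_1p_2$ and $p_0'p_1'p_2'$, so that the lateral edges are $e_j=p_j'-p_j$.

\subsection{Comparison with a Regular Frustum}
We call the direction of $\bar e=\frac13\sum e_j$ vertical, put $h=|\bar e|$, and identify the horizontal plane with $\mathbb C$. Let $\omega=e^{2\pi i/3}$. The horizontal projection of the triangle with vertices $p_j+te_j$ can be written as $z_0(t)+Z(t)\omega^j+W(t)\omega^{-j}$, with coefficients affine in $t$. Its signed area is $\frac{3\sqrt3}{4}(|Z|^2-|W|^2)$.

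For $0\le t\le1$ these triangles sweep out $K$, and their centroids move with velocity $\bar e$. Choose the orientation suitably, and put $R=|Z(0)|$, $R'=|Z(1)|$. Then
\begin{equation}\label{eq:volfr}
V=\frac{3\sqrt3}{4}\,h\int_0^1\big(|Z|^2-|W|^2\big)\,dt\le\frac{\sqrt3}{4}\,h\,(R^2+RR'+R'^2).
\end{equation}

Let $\ell_j$ be the side lengths of $p_0p_1p_2$. Let $\psi_j$ be the angles between these sides and the corresponding sides of the horizontal equilateral triangle $(Z(0)\omega^j)_j$. (If $Z(0)=0$, use the triangle $(\omega^j)_j$.) The terms containing $W$ cancel in the sum, so
\begin{equation}\label{eq:psi}
\sum_j\ell_j\cos\psi_j=3\sqrt3\,R .
\end{equation}
The same holds for the other triangle. Next, rotate $e_j$ about the vertical by $\omega^{-j}$ and add the three vectors. The sum has vertical part $3h$ and horizontal part $3(Z(1)-Z(0))$. Thus
\[
\sum_j|e_j|\ge E:=3\sqrt{h^2+(R-R')^2}.
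\]
It follows that $L\ge\widehat L:=E+3\sqrt3(R+R')$. Put $\lambda=\widehat L/3$, and define $a$ and $u$ by
\[
E=\lambda(1+2a),\qquad 3\sqrt3\,R=\lambda(1-a+u),\qquad 3\sqrt3\,R'=\lambda(1-a-u).
\]
Then $-\frac12<a<1$, $|u|\le1-a$, and $9h^2=\lambda^2\big((1+2a)^2-\frac43u^2\big)$. Inequality \eqref{eq:volfr} becomes
\begin{equation}\label{eq:G}
L_0V^{1/3}\le\widehat L\,G^{1/6},\qquad G=\Big((1+2a)^2-\tfrac43u^2\Big)\Big((1-a)^2+\tfrac13u^2\Big)^2>0 .
\end{equation}

\begin{lemma}\label{lem:G}
We have $G\le1$, with equality only for $a=u=0$. If $\log G>-0.024$, then $|a|\le0.07$, $|u|\le0.21$, and $-\log G\ge0.6\,(u-a)_+^2$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:A}.
\end{proof}

\begin{theorem}\label{th:prism}
A polyhedron of prism type satisfies $L\ge L_0V^{1/3}$, with equality only if it is a regular prism.
\end{theorem}

\begin{proof}
The inequality follows from \eqref{eq:G} and Lemma~\ref{lem:G}. In the case of equality, $a=u=0$ and $L=\widehat L$. Then both triangles are horizontal and equilateral, the lateral edges are vertical, and all edges have length $\lambda/3$.
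\end{proof}

\subsection{Absence of Sharp Vertices}
\begin{definition}
A vertex $O$ of degree three is \emph{sharp} if there are points on its three edge rays, at distances $y_1,y_2,y_3>0$ from $O$, which span a triangle of perimeter less than $y_1+y_2+y_3$.
\end{definition}

It is convenient to scale so that $L=3V$. The regular prism then has edge length $L_*=(324\sqrt3)^{1/2}=23.689\ldots$, and in general $L_0V^{1/3}=L^{1/3}L_*^{2/3}$.

\begin{theorem}\label{th:sharp}
A polyhedron of prism type with $L=3V\le23.83$ has no sharp vertex.
\end{theorem}

\begin{proof}
Suppose that $p_0$ is sharp. We will shorten the edge $e_0$ and obtain a polyhedron that violates Theorem~\ref{th:prism}. Let $P$ and $3\beta$ be the perimeter and the area of $p_0p_1p_2$. Let $\theta$ be its angle at $p_0$, and let $\ell_1,\ell_2$ be the two sides at $p_0$.

\smallskip\emph{Step 1: bounds on the shape.} By Theorem~\ref{th:prism}, $L\ge L_0V^{1/3}\ge L_*$, and the hypothesis gives $L-L_0V^{1/3}\le0.094$. Put $\Delta=L-\widehat L\ge0$. By \eqref{eq:G},
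\[
\Delta+\widehat L\,(1-G^{1/6})\le0.094,\qquad L_*\le\widehat L\le23.83 .
\]
So $\log G>-0.024$, and Lemma~\ref{lem:G} applies. As $\lambda\ge7.89$, it gives $P\ge5.6$ and $h\ge2.17$. It also gives $1-G^{1/6}\ge0.0998\,(u-a)_+^2$. Moreover,
\[
\lambda(u-a)=3\sqrt3R-\lambda\ge P-\Delta-\tfrac13(23.83-\Delta)\ge P-8.01 .
\]
Therefore
\begin{equation}\label{eq:budget}
\Delta+0.0376\,(P-8.01)_+^2\le0.094 ,
\end{equation}
and in particular $P\le9.6$. All this holds for either triangle.

By \eqref{eq:psi} we have $\sum\ell_j(1-\cos\psi_j)\le\Delta$. The heights of two vertices of one triangle thus differ by at most $\sqrt{2\cdot4.8\,\Delta}\le0.96$. Hence $|e_0|\ge h-\frac43\cdot0.96>0.45$.

An angle of the triangle differs from $60\dg$ by at most the sum of the $\psi_j$ of its two sides. Let $\frac\pi3-\vartheta$ be the smallest angle. Its two sides have length at least $P/4$, so their $\psi_j$ are below $0.38$ and satisfy $1-\cos\psi_j\ge0.49\,\psi_j^2$. The reciprocals of these two lengths sum to at most $6/P$. By the Cauchy--Schwarz inequality,
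\begin{equation}\label{eq:angle}
\Delta\ge0.0816\,P\vartheta^2 .
\end{equation}
So all angles are at least $34\dg$, and all sides are at least $P\sin17\dg/(1+\sin17\dg)\ge0.226\,P$. Also $\theta\le100\dg$, since otherwise $\Delta\ge2\cdot0.226\,P(1-\cos20\dg)>0.094$. If $\theta\le60\dg$, then one of $\ell_1,\ell_2$ is at least $P/3$. Consequently
\[
\frac1{2\ell_1}+\frac1{2\ell_2}\le\frac\kappa P,\qquad
\kappa=\begin{cases}3.72&\text{if }\theta\le60\dg,\\4.43&\text{if }\theta>60\dg.\end{cases}
\]

\smallskip\emph{Step 2: the competitor.} Let $m\pm d$ be the two other face angles at $p_0$. Put $w=\cos d$. By the triangle inequality for angles, $w\ge\cos(\theta/2)$. Let $z$ be the sine of the angle between $e_0$ and the plane $p_0p_1p_2$.

Move $p_0$ along $e_0$ by $\delta=0.45$. The new polyhedron $K'$ is of prism type, with $V(K')=V-\beta z\delta$. The cosine rule gives
\[
L(K')\le L-\delta(1+2w\cos m)+\delta^2\kappa/P .
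\]
Here $\beta\le P^2/(36\sqrt3)<1.48$ and $V\ge7.89$, so $\beta z\delta/V\le0.085$. On $[0,0.085]$ we have $(1-x)^{1/3}\ge1-x/3-0.118x^2$. Using also $L_0V^{1/3}\le3V$, we obtain
\[
L_0V(K')^{1/3}\ge L_0V^{1/3}-\beta z\delta-0.045\,\beta^2\delta^2 .
\]
Theorem~\ref{th:prism} for $K'$ now yields
\begin{equation}\label{eq:move}
\delta\Psi-\delta^2\Big(\frac\kappa P+0.045\,\beta^2\Big)\le0.094,\qquad\Psi:=1+2w\cos m-\beta z .
\end{equation}

\smallskip\emph{Step 3: sharpness makes $\Psi$ large.} Define $\varphi\in(0,90\dg)$ by $\cos\varphi=1-\sin(\theta/2)$. Take points at distances $y_1,y_2$ on the two sides, and at distance $y_3$ on the ray of $e_0$. The first two points are at least $(y_1+y_2)\sin(\theta/2)$ apart. The $i$-th and the third point are at least $y_i\cos\varphi-y_3\cos(m\pm d+\varphi)$ apart, as one sees by projecting onto a line in their face. So the three points span a perimeter of at least
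\[
y_1+y_2+2w\sin(m+\varphi-90\dg)\,y_3 .
\]
As $p_0$ is sharp, $\sin(m+\varphi-90\dg)<1/(2w)$. Now $m<180\dg-\theta/2$ and $\varphi\le30\dg+\theta/2$, so $m+\varphi-90\dg<120\dg$. Also $1/(2w)\le1/(2\cos50\dg)<\sin120\dg$. Therefore
\begin{equation}\label{eq:m}
m<90\dg-\varphi+\arcsin\frac1{2w}.
\end{equation}
The Gram determinant of the three edge directions gives
\begin{equation}\label{eq:z}
z^2=\frac{\sin^2m-\sin^2(\theta/2)}{\cos^2(\theta/2)}\Big(1-\frac{\sin^2d}{\sin^2(\theta/2)}\Big)\le\sin^2m\,\Big(1-\frac{\sin^2d}{\sin^2(\theta/2)}\Big).
\end{equation}
Let $\bar\beta\ge\max\{1,\beta\}$. We claim that
\begin{equation}\label{eq:Psi}
\Psi\ge1+2\cos m_1-\bar\beta\sin m_1 ,
\end{equation}
where $m_1$ is any angle in $[120\dg-\varphi,\,76\dg]$ if $\theta\le60\dg$, and $m_1=65.3\dg$ if $\theta>60\dg$.

Let $\theta\le60\dg$, and put $\eta=1-w\le0.134$. Then $m_1\ge60\dg$. By \eqref{eq:z}, $z\le w^4\sin m\le(1-3.26\eta)\sin m$. By \eqref{eq:m} and convexity, $m\le m_1+0.7\eta$ in radians, which is less than $90\dg$. Hence
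\[
2w\cos m\ge2\cos m_1-2.4\,\eta,\qquad z\le\sin m_1-2.4\,\eta .
\]
Since $\bar\beta\ge1$, this proves \eqref{eq:Psi}.

Let $\theta>60\dg$. The function $90\dg-\varphi+\arcsin\big(1/(2\cos\frac\theta2)\big)$ of $\theta$ is convex, and it is below $65.3\dg$ at both $60\dg$ and $100\dg$. So $m\le m_1$. By \eqref{eq:z}, $z\le w\sin m$. Hence $\Psi\ge1+w(2\cos m_1-\bar\beta\sin m_1)$. The bracket is negative, and \eqref{eq:Psi} follows.

\smallskip\emph{Step 4: contradiction.} Choose the row of Table~\ref{tab:3} that contains $\theta$. Let $\theta_0$ be the right endpoint of its interval, or $60\dg$ in the last row. The bound $P\le P_{\max}$ follows from \eqref{eq:budget} and \eqref{eq:angle}, because the smallest angle is at most $\theta_0$. By Lhuilier's formula for triangles we may take
\[
\bar\beta=\max\Big\{1,\frac{P^2}{12\,T}\Big\},\qquad T=\cot\frac{\theta_0}2+2\cot\Big(45\dg-\frac{\theta_0}4\Big).
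\]
By \eqref{eq:Psi}, the left hand side of \eqref{eq:move} is at least
\[
H(P)=0.45\,(1+2\cos m_1-\bar\beta\sin m_1)-0.45^2\Big(\frac\kappa P+0.045\,\bar\beta^2\Big).
\]
This is a concave function of $P$. By the table it exceeds $0.094$ at both ends of $[5.6,P_{\max}]$, which contradicts \eqref{eq:move}.
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{c|cccc|cc}
$\theta$&$m_1$&$T$&$\kappa$&$P_{\max}$&$H(5.6)$&$H(P_{\max})$\\\hline
$[34\dg,40\dg]$&$75.1\dg$&5.6037&3.72&8.52&0.102&0.112\\
$[40\dg,45\dg]$&$71.2\dg$&5.4074&3.72&9.09&0.170&0.099\\
$[45\dg,50\dg]$&$68.2\dg$&5.2838&3.72&9.39&0.222&0.105\\
$[50\dg,60\dg]$&$65.3\dg$&5.1961&3.72&9.60&0.273&0.123\\
$(60\dg,100\dg]$&$65.3\dg$&5.1961&4.43&9.60&0.247&0.108
\end{tabular}
\medskip
\caption{The five ranges of $\theta$, with lower bounds for $H$.}\label{tab:3}
\end{table}

\section{Solution of Problem $\Pedge$}\label{sec:proof}

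\subsection{Optimality Condition for a Cap}
Let $K$ be a competitive solution of $\Pn$, scaled so that $L=3V$. Then $L\le L_*$. By Theorem~\ref{th:rest}, the total perimeter $\Pi$ and the total area $S$ of the minor faces satisfy
\begin{equation}\label{eq:PiS}
\Pi\le2.18,\qquad S\le0.175 .
\end{equation}
Since $L=3V$, minimality means that $\dot L=\dot V$ along every smooth two-sided deformation of $K$ that preserves the combinatorial type.

For a nonempty cap, let $\Lambda$ be the total length of the edges of its faces, each edge counted once. Let $\Sigma$ be its area, and let $\Pi_0$ be the sum of the perimeters of its faces. Then $\Lambda\le\Pi_0$.

\begin{lemma}\label{lem:cap}
The planes of the three faces bordering a nonempty cap meet in a point $O$ beyond the cap. Deleting the half spaces of the cap adds $O$ as a sharp vertex. It increases $L$ by a number $D$ and $V$ by $D/3$, where
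\[
0<D\le\frac{\Sigma\Lambda}{3-\Sigma}.
\]
\end{lemma}

\begin{proof}
The three bordering faces are pairwise adjacent. So their half spaces intersect in a triangular cylinder or in a trihedral cone, and $K$ has an edge of positive length on each of the three edges of this region. The other faces of $K$ fall into two connected families, one at each end of these three edges, and no face of one family is adjacent to a face of the other. In the case of a cone with apex $O$, the \emph{near} family consists of the faces whose planes separate $O$ from $K$, and it may be empty. One family contains the two other principal faces, since these are adjacent. The cap is therefore the other family.

In the case of a cylinder, translate all planes of the cap outwards along the axis, at unit speed. This preserves the combinatorial type. We get $3=\dot L=\dot V\le\Sigma$, contrary to \eqref{eq:PiS}.

In the case of a cone, let $y_1,y_2,y_3$ be the distances from $O$ to the points where the three edges meet the cap. For a face $f$ of the cap, let $A_f$ be its area and $H_f$ the distance from $O$ to its plane. Apply the homotheties with centre $O$ to the planes of the cap. This too preserves the combinatorial type, even if the cap has vertices of degree more than three.

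If the cap is the far family, then $\dot L=\dot V$ reads $\sum y_i+\Lambda=\sum A_fH_f$. The right hand side is at most $\Sigma(y_1+\Lambda)$, which is impossible. So the cap is the near family, and the condition reads
\[
D:=y_1+y_2+y_3-\Lambda=\sum_fA_fH_f>0 .
\]
Deleting the cap changes $L$ by $D$, and adds the volume $\frac13\sum A_fH_f=D/3$. The boundary of the cap is a closed curve through the three points at distances $y_i$. It has length at most $\Lambda<\sum y_i$, so $O$ is sharp.

Finally, the plane of $f$ separates $O$ from these three points. Hence $H_f\le\min y_i\le(D+\Lambda)/3$. So $D\le\Sigma(D+\Lambda)/3$, which is the stated bound.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $K_0$ be a competitive polyhedron with $n$ faces, and let $K$ be any solution of $\Pn$, scaled so that $L=3V$. Then $K$ is competitive as well.

Delete all caps of $K$. Deleting one cap only prolongs three edges between principal faces, and leaves the other caps unchanged. The three faces bordering an empty cap already meet in a vertex. By Lemma~\ref{lem:cap} we therefore obtain a polyhedron $\widetilde K$ of prism type, with $L(\widetilde K)=3V(\widetilde K)$. By \eqref{eq:PiS},
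\[
L(\widetilde K)\le L_*+\frac{S\,\Pi}{3-S}\le23.69+0.136<23.83 .
\]
By Theorem~\ref{th:sharp}, $\widetilde K$ has no sharp vertex. By Lemma~\ref{lem:cap}, all caps of $K$ are then empty. So $K$ is a competitive polyhedron of prism type, and by Theorem~\ref{th:prism} it is a regular prism.

Thus the minimum in $\Pn$ is $L_0$. In particular $K_0$ is itself a solution of $\Pn$, and hence a regular prism. So the regular prisms are the only competitive polyhedra, which is the assertion of the theorem. \hfill$\Box$

\section{Conclusion}
We have shown in Theorem~\ref{th:main} that problem $\Pedge$ has a solution, that it is unique up to similarity, and that it is the prism proposed by Melzak. The same prism solves $\Pn$ for every $n\ge5$. The proof needs no enumeration of combinatorial types: Theorems~\ref{th:five} and~\ref{th:rest} hold for any number of faces, and Lemma~\ref{lem:cap} treats a whole cap at once. Convexity is used throughout, and we make no claim about nonconvex polyhedra.

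\appendix

\section{Proof of Lemma~\ref{lem:G}}\label{app:A}
For $0.12\le a\le0.38$, the inequality of arithmetic and geometric means gives
\[
G\le\tfrac{16}{27}\Big((1-a)^2+\tfrac14(1+2a)^2\Big)^3\le0.93 .
\]
For $a\ge0.38$, the bound $|u|\le1-a$ gives $G\le\frac{16}9(1+2a)^2(1-a)^4\le0.82$. In both cases $\log G<-0.024$.

Now let $a\le0.12$. Using $\log(1+x)\le x$, we find $\log G\le g(a)-k(a)u^2$, where
\[
g(a)=2\log(1+2a)+4\log(1-a)\le-6a^2+4a^3,\qquad k(a)=\frac4{3(1+2a)^2}-\frac2{3(1-a)^2}>0 .
\]
This proves the first claim.

Suppose $\log G>-0.024$. The bound on $g$ gives $|a|\le0.07$. If $a\le0$, then $k(a)\ge\frac23$. So $-\log G\ge6a^2+\frac23u^2\ge0.6\,(u-a)^2$ by the Cauchy--Schwarz inequality, and $|u|\le0.19$.

If $0<a\le0.07$, then $k$ is convex on $[0,a]$, so $k(a)\ge\frac23(1-10a)$. Thus
\[
-\log G\ge5.7\,a^2+\tfrac23(1-10a)\,u^2 .
\]
For $|u|\ge0.21$ the right hand side is at least $5.7a^2-0.294a+0.0294>0.024$. Hence $|u|\le0.21$. If $u>a$, put $p=\min\{u-a,\,0.2\}$. Then
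\[
(1-10a)(a+p)^2=p^2+2ap(1-5p)+a^2(1-10a)-20a^2p\ge p^2-4a^2 ,
\]
so $-\log G\ge\frac23p^2$. This forces $p<0.2$, that is, $p=u-a$. \hfill$\Box$

\section{Existence of Solutions of $\Pn$}\label{app:B}
Take a minimizing sequence with $V=1$. The diameters are at most $L$, hence bounded. After translating and passing to a subsequence, the polyhedra and each of their faces converge in the Hausdorff metric. The limit $K$ is a convex polyhedron of volume $1$ with at most $n$ faces.

Each two-dimensional limit of faces lies in exactly one face of $K$, and these limits cover $\partial K$. By Cauchy's formula, the perimeter of planar convex sets is continuous, and it is subadditive under finite coverings. Since $2L$ is the sum of the perimeters of the faces, $L(K)$ is at most the infimum.

\begin{thebibliography}{99}

\bibitem{Aberth} O.~Aberth, An isoperimetric inequality for polyhedra and its application to an extremal problem, \emph{Proc. London Math. Soc.} (3) 13 (1963), 322--336.

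\bibitem{Berger} S.~Berger, \emph{Edge length minimizing polyhedra}, Ph.D. thesis, Rice University, 2001.

\bibitem{BE} A.~S.~Besicovitch and H.~G.~Eggleston, The total length of the edges of a polyhedron, \emph{Quart. J. Math. Oxford} (2) 8 (1957), 172--190.

\bibitem{CFG} H.~T.~Croft, K.~J.~Falconer and R.~K.~Guy, \emph{Unsolved Problems in Geometry}, Springer, 1991.

\bibitem{FT} L.~Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.

\bibitem{KLL} M.~Kadlicsk\'o, Z.~L\'angi and S.~Lyu, On the edge densities of normal, convex mosaics, arXiv:2312.08050.

\bibitem{Komhoff} M.~K\"omhoff, On a 3-dimensional isoperimetric problem, \emph{Canad. Math. Bull.} 13 (1970), 447--449.

\bibitem{Melzak} Z.~A.~Melzak, Problems connected with convexity, \emph{Canad. Math. Bull.} 8 (1965), 565--573.

\bibitem{Rentzmann} S.~Rentzmann, \emph{The Melzak problem for triangulated convex polytopes}, Ph.D. thesis, Texas A\&M University, 2000.

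\bibitem{Schneider} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Schoenberg} I.~J.~Schoenberg, The finite Fourier series and elementary geometry, \emph{Amer. Math. Monthly} 57 (1950), 390--404.

\bibitem{Scott} R.~C.~Scott, Minimizing the mass of the codimension two skeleton of convex, unit volume polyhedra, \emph{Indiana Univ. Math. J.} 55 (2006).

\bibitem{Valfells} \'A.~Valfells, Minimizing edge-length polyhedrons, arXiv:2304.10017.

\end{thebibliography}

\end{document}
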